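\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}

\def\demo{\noindent{\bf Proof. }}
\def\xx{{\bf x}}
\def\bt{{\bf t}}
\def\ff{{\bf f}}
\def\fm{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\RG{{\bf R}\Gamma}
\def\Lot{\otimes^{\bf L}}
\def\hht{{\rm ht}\,}
\def\Spec{{\rm Spec}\,}
\def\Hom{{\rm Hom}}

\begin{document}

\begin{center}
{\Large\sc A Brian\c con--Skoda theorem for the equations of Rees algebras}
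\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The defining ideal $\cJ$ of the Rees algebra of an ideal $I$ is the saturation $\cL:I^\infty$ of the defining ideal of its symmetric algebra. We prove that in any Noetherian local ring or affine algebra a single exponent works for all ideals. In a regular local ring of any characteristic one has $\cJ=\cL:I^{\ell-1}$, where $\ell$ is the analytic spread, and this exponent is sharp. For licci ideals the codimension replaces the analytic spread, both here and in the Brian\c con--Skoda theorem. In particular, $\cJ=\cL:I$ for every perfect ideal of codimension $2$, with no assumption on the dimension, on the Hilbert--Burch matrix or on local numbers of generators. For perfect ideals of codimension $3$ we show that no exponent independent of the dimension exists.
\end{abstract}

\section*{Introduction}

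Nearly every known description of the equations of a Rees algebra rests on generic conditions on the ideal. This work asks what remains true when all such conditions are dropped.

Let $R$ be a Noetherian ring and let $I=(f_1,\ldots,f_n)\subset R$ be an ideal containing a regular element. Write its symmetric algebra and its Rees algebra as quotients
$$\cS(I)=R[\bt]/\cL,\qquad \cR(I)=R[\bt]/\cJ$$
of $R[\bt]=R[t_1,\ldots,t_n]$. The ideal $\cL$ is read off the syzygies of $I$, and $\cJ=\cL:I^\infty$. An equation of degree $s$ in $\bt$ is multiplied into $\cL$ by $I^{s-1}$. This gives no uniform control, since the degrees of minimal equations are unbounded already for three binary forms.

Finding the step at which a saturation stops is a basic part of the known results. For a linearly presented codimension $2$ perfect ideal of $k[\xx]=k[x_1,\ldots,x_d]$ satisfying $(G_d)$, the theorem of Morey and Ulrich (\cite{MU}) gives $\cJ=\cL:(\xx)$. If one column of the Hilbert--Burch matrix has higher degree, the exponent of $(\xx)$ becomes that degree (\cite{BM}). Other bounds, depending on the degrees of the generators, hold when $\dim R/I\leq 1$ (\cite{BJ}, \cite{EHU}).

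The study of codimension $2$ perfect ideals without $(G_d)$ was taken up by Lan (\cite{Lan}) and by Doria, Ramos and Simis (\cite{DRS}), for linear matrices in three variables. The latter paper is our starting point. It stresses that no general theory is available for these ideals once the generic conditions are removed. Costantini, Price and Weaver (\cite{CPW1}, \cite{CPW2}) have since treated any number of variables, for linear matrices of rank one modulo a subset of the variables. There too $\cJ$ is a single colon of $\cL$.

We show that a colon formula holds for all ideals, provided one divides by a power of $I$ itself. The exponent is the one in the Brian\c con--Skoda theorem $\overline{I^{s+\ell-1}}\subset I^s$ of Lipman and Sathaye (\cite{LS}), where $\ell$ is the analytic spread. The reason is that, after a faithfully flat extension, these inclusions lift to a homomorphism of $\cS(I)$-modules
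$$\bigoplus_{s\geq 0}\overline{I^{s+\ell-1}}\longrightarrow \cS(I).$$
To our knowledge, no bound for the saturation exponent in terms of the ring alone was known.

The methods owe much to the literature on that theorem. Pulling a Buchsbaum--Eisenbud complex back to a blowup and returning by a derived splitting is the method of Ma, McDonald, R.G. and Schwede (\cite{MMRS}). The passage from one uniform multiplier to a uniform exponent follows Huneke (\cite{HuUnif}). The use of duality and of the Koszul complex on the blowup goes back to \cite{LS} and \cite{Lip}, and the passage from a reduction to the ideal was suggested by the coefficient ideals of \cite{AH}. Those works concern containments between ideals of $R$, whereas we deal with the relations among generators.

The contents of the sections are as follows.

Section 1 fixes the notation and states the splitting and vanishing theorems to be used.

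Section 2 proves that a uniform exponent exists. It needs no vanishing theorem.

Section 3 constructs the above lifting by duality and obtains the sharp exponent in a regular ring.

Section 4 deals with three classes of perfect ideals: licci ideals, ideals of codimension $2$, and monomial ideals of codimension $3$.

The main results are these:
\begin{itemize}
\item Theorem~\ref{uniform} shows that if $R$ is a Noetherian local ring, or is essentially of finite type over a field, there is an integer $e$ such that $I^e\cJ\subset\cL$ for every ideal $I$.

\item Theorem~\ref{sharp} says that if $R$ is a regular local ring then the ideal $\overline{I^{\ell-1}}\,\cS(I)$ is torsion-free. Hence $\cJ=\cL:f^{\ell-1}$ for any one nonzero $f\in I$.

\item Theorem~\ref{licci} proves that for a licci ideal of codimension $h$ in a regular local ring one has $\cJ=\cL:f^{h-1}$ and $\overline{I^{s+h-1}}\subset I^s$ for all $s$.

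\item Theorem~\ref{codim3} shows that for perfect ideals of codimension $3$ both conclusions fail, whatever fixed exponent is put in place of $h-1$.
\end{itemize}

These results describe $\cJ$ as a colon ideal, or by a bounded number of syzygy computations. They do not list its minimal generators, nor do they decide when $\cR(I)$ is Cohen--Macaulay.

\section{Ideal theoretic and cohomological tools}

Let $\ff=f_1,\ldots,f_n$ generate an ideal $I$ of a Noetherian ring $R$. The kernel $\cJ$ of
$$R[\bt]\longrightarrow \cR(I)=R[IT],\qquad t_i\mapsto f_iT,$$
is spanned by the forms $F$ with $F(\ff)=0$. Its linear forms generate $\cL$. We let $\cK\subset\cL$ be the ideal generated by the Koszul relations $f_it_j-f_jt_i$. All three ideals commute with flat base change. We set $\cA:=\cJ/\cL\subset\cS(I)$.

A bar denotes integral closure. If $R$ is local, $\ell(I)$ is the analytic spread of $I$. When the residue field is infinite, $I$ has a reduction generated by $\ell(I)$ elements.

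Suppose that $R$ is a domain and $I\neq 0$. Then $\cA$ is the $R$-torsion of $\cS(I)$, and $\cR(I)$ is a module over $\cS(I)$.

\begin{Lemma}\label{section}
In this situation, let $\fb\subset R$ be an ideal.
\begin{enumerate}
\item[{\rm (a)}] If the inclusion $\fb\subset R$ extends to an $\cS(I)$-linear map $\fb\cR(I)\to\cS(I)$, then $\fb\cS(I)$ is torsion-free.
\item[{\rm (b)}] If $\fb\cS(I)$ is torsion-free, then $\cJ\cap\fb R[\bt]\subset\cL$, and $\cJ=\cL:g$ for every nonzero $g\in\fb$.
\end{enumerate}
\end{Lemma}
\demo (a) The composite $\fb\cS(I)\to\fb\cR(I)\to\cS(I)$ fixes the generating set $\fb$, so it is the inclusion. Thus $\fb\cS(I)$ embeds in $\cR(I)$.

(b) The first assertion restates $\cA\cap\fb\cS(I)=0$. It gives $g\cJ\subset\cL$. Conversely, $\cL:g\subset\cJ:g=\cJ$. \qed

\medskip

Let ${\bf D}(R)$ denote the derived category of $R$. We quote two theorems. The first is Bhatt's derived direct summand theorem (\cite{BhattDS}).

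\begin{Theorem}\label{split}
If $R$ is regular and $X\to\Spec R$ is proper and surjective, then $R\to\RG(X,\cO_X)$ has a left inverse in ${\bf D}(R)$.
\end{Theorem}

For an integral scheme $X$, let $X^+$ be its normalization in an algebraic closure of its function field.

\begin{Theorem}\label{vanish}
Let $(R,\fm)$ be a complete regular local ring of dimension $d$. Let $X\to\Spec R$ be projective and birational, with $X$ integral, and let $M$ be a globally generated line bundle on $X$.
\begin{enumerate}
\item[{\rm (a)}] If $R/\fm$ has characteristic $0$ and $X$ is regular, then $H^i_\fm(\RG(X,M^{-1}))=0$ for $i<d$.
\item[{\rm (b)}] If $R/\fm$ has positive characteristic, then $H^i_\fm(\RG(X^+,M^{-1}))=0$ for $i<d$.
\end{enumerate}
\end{Theorem}

Part (a) is the dual form of Murayama's theorem \cite[Theorem B]{Mur}. Part (b) is Bhatt's vanishing theorem (\cite{BhattCM}) as formulated in \cite[Section 3]{BMP}. Both are stated there for big and semiample line bundles. Relative to a birational morphism every line bundle is big, so $M=\cO_X$ is allowed.

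\section{Uniform exponents}

\subsection{The Koszul relations on the blowup}

Let $X$ be a scheme over $R$. We say that $c\in R$ is a {\em splitting element} for $X$ if multiplication by $c$ on $R$ factors in ${\bf D}(R)$ through the natural map $R\to\RG(X,\cO_X)$.

\begin{Proposition}\label{koszul}
Let $R$ be a Noetherian domain and let $X\to\Spec R$ be the blowup of a nonzero ideal $I=(\ff)$. Suppose that its fibers have dimension less than $m$ and that $c$ is a splitting element for $X$. Then $cI^m\cJ\subset\cK$.
\end{Proposition}
\demo Fix a degree $s\geq 1$ and set $P={\mathbb Z}[X_1,\ldots,X_n]$. The ideal $(X_1,\ldots,X_n)^s$ has a finite free resolution $C_\bullet$ whose differentials are matrices of linear forms (\cite{BE}). Here $C_0=P[\bt]_s$, the augmentation is $t_i\mapsto X_i$, and the image of $C_1$ is the degree $s$ part of the ideal $(X_it_j-X_jt_i)$. Let $C(\ff)$ be the complex over $R$ obtained by $X_i\mapsto f_i$. Then
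$$H_0(C(\ff))=(R[\bt]/\cK)_s.$$
Set $L=I\cO_X$, and let $\cN$ be the kernel of the map of complexes $C(\ff)\otimes\cO_X\to L^s$ given by evaluation at $\ff$.

\smallskip

{\sc Claim:} The homology sheaves of $\cN$ are annihilated by $I$.

\smallskip

Take an affine open set $\Spec S$ on which $L$ is generated by one element $\varepsilon$. Write $\ff=\varepsilon{\bf g}$, where ${\bf g}$ generates the unit ideal. The augmented complex $C({\bf g})\to S\to 0$ is exact, because $C_\bullet\to P\to 0$ becomes split exact on inverting any $X_i$. The differentials of $C(\ff)$ are $\varepsilon$ times those of $C({\bf g})$, and its augmentation is $\varepsilon^s$ times that of $C({\bf g})$. So $\cN$ has the same cycles as this exact complex, and its boundaries are $\varepsilon$ times the cycles. This proves the claim.

Coherent sheaves on $X$ have no cohomology in degrees $\geq m$. Hence ${\mathbb H}^0(X,\cN)$ has a filtration by subquotients of the $m$ modules $H^i(X,H_i(\cN))$, $0\leq i<m$. By the claim, it is annihilated by $I^m$.

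A form $F\in\cJ_s$ is a global section of $\cN_0$. Therefore the image of its class $[F]$ under
$$H_0(C(\ff))\longrightarrow{\mathbb H}^0(X,C(\ff)\otimes\cO_X)=H_0\big(C(\ff)\otimes_R\RG(X,\cO_X)\big)$$
comes from ${\mathbb H}^0(X,\cN)$, and so is annihilated by $I^m$. The map $\RG(X,\cO_X)\to R$ furnished by the hypothesis sends this image to $c[F]$. Thus $cI^m[F]=0$. \qed

\begin{Remark}\rm
In a regular local ring one may take $c=1$, so that $\cJ=\cK:I^{\ell(I)}$. The same holds in a pseudo-rational local ring, where $1$ is a splitting element for every blowup (see \cite{MMRS}).
\end{Remark}

\subsection{Arbitrary local rings and affine algebras}

A version of the next lemma, based on regular alterations, appears in \cite{MMRS}.

\begin{Lemma}\label{multiplier}
Let $R$ be a complete Noetherian local domain, or a domain of finite type over an algebraically closed field. There is a nonzero $c\in R$ which is a splitting element for the blowup of every nonzero ideal.
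\end{Lemma}
\demo The ring $R$ is finite over a regular subring $A$, with separable extension of fraction fields. This follows from separable Noether normalization, from Cohen's theorem, or, for complete rings of positive characteristic, from the Cohen--Gabber theorem (\cite{GO}).

Set $W={\bf R}\Hom_A(R,A)$, a bounded complex of $R$-modules with finitely generated cohomology. By adjunction the trace ${\rm Tr}:R\to A$ gives a map $\theta:R\to W$ in ${\bf D}(R)$, which is an isomorphism over the fraction field of $R$. Morphisms from $W$ to $R$ commute with localization. Hence there is $\psi:W\to R$ such that $\psi\theta$ is multiplication by some $c\neq 0$.

Let $X$ be the blowup of a nonzero ideal of $R$. By the flattening theorem of \cite{RG}, there is a birational blowup $Y\to\Spec A$ over which the strict transform $X'$ of $X$ is flat. Being proper, flat and generically finite, $X'\to Y$ is finite and locally free. Its trace and Theorem~\ref{split} yield maps
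$$\RG(X,\cO_X)\to\RG(X',\cO_{X'})\to\RG(Y,\cO_Y)\to A$$
in ${\bf D}(A)$, whose composite restricts to ${\rm Tr}$ on $R$. By adjunction, $\theta$ factors through $\RG(X,\cO_X)$ in ${\bf D}(R)$. So does $\psi\theta$. \qed

\begin{Theorem}\label{uniform}
Let $R$ be a Noetherian local ring, or a ring essentially of finite type over a field. There is an integer $e$, depending only on $R$, such that
$$I^e\cJ\subset\cK\subset\cL$$
for every ideal $I$ and every finite set of generators of $I$. In particular, $\cJ=\cK:I^e=\cL:I^e$ whenever $I$ contains a regular element.
\end{Theorem}
\demo The containment passes to localizations and descends along faithfully flat maps. So we may assume that $R$ is complete local, or of finite type over an algebraically closed field.

For a finitely generated $R$-module $M$, let $\cJ(M)\subset M[\bt]$ be spanned by the forms $F$ with $F(\ff)=0$ in $M$. It contains $\cK M[\bt]$. Call $e\geq 1$ an {\em exponent} for $M$ if $I^e\cJ(M)\subset\cK M[\bt]$ for every finite sequence $\ff$ in $R$.

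\smallskip

{\sc Claim:} If $M'\subset M$ has exponent $e'$ and $M/M'$ has exponent $e''$, then $M$ has exponent $e'+e''$.

\smallskip

Indeed, for a form $F\in\cJ(M)$ and $a\in I^{e''}$ we can write $aF=K+G$, with forms $K\in\cK M[\bt]$ and $G\in M'[\bt]$. Evaluation at $\ff$ shows that $G\in\cJ(M')$, and the claim follows.

By prime filtrations it now suffices to show that every domain $D=R/p$ has an exponent. By Noetherian induction we may assume this for all primes strictly containing $p$. Let $c\in D$ be as in Lemma~\ref{multiplier}. By the claim, $D/cD$ has an exponent $e''$. Set $m=\dim D+1$.

We may assume that $ID\neq 0$. For a form $F\in\cJ(D)$ and $a\in I^{e''}$, write $aF=K+cG$ with forms $K\in\cK D[\bt]$ and $G\in D[\bt]$. Then $cG(\ff)=0$, so $G\in\cJ(D)$. Proposition~\ref{koszul} gives $cI^mG\subset\cK D[\bt]$. Hence $e''+m$ is an exponent for $D$.

The last assertion holds because a regular element of $R$ is regular on $\cR(I)$. \qed

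\begin{Question}\rm
Does Theorem~\ref{uniform} hold in every excellent ring of finite dimension, as the uniform Artin--Rees theorem does by \cite{MMRS}?
\end{Question}

\section{The role of duality}

\subsection{Lifting to a specialized Rees algebra}

Throughout this subsection $A$ is a regular local ring and $\fa\subset A$ is an ideal satisfying the following condition:
\begin{quote}
$(\ast)$\quad $\fa$ has codimension $h\geq 2$, it is generically a complete intersection, and ${\rm gr}_\fa(A)$ is Gorenstein.
\end{quote}
The basic example is a complete intersection. We shall specialize $\fa$ along an arbitrary ring homomorphism.

\begin{Lemma}\label{kappa}
Let $Y$ be the blowup of $\fa$ and set $L=\fa\cO_Y$. There are morphisms
$$\kappa_s:L^{s+h-1}\longrightarrow\fa^s\Lot_A\cO_Y\qquad(s\geq 0)$$
in the derived category of $Y$ such that:
\begin{enumerate}
\item[{\rm (a)}] $\kappa_{s+1}\circ a=(a\otimes 1)\circ\kappa_s$ for every $a\in\fa$, where $a$ denotes the multiplication maps $L^{s+h-1}\to L^{s+h}$ and $\fa^s\to\fa^{s+1}$;
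\item[{\rm (b)}] $\kappa_0$ is the inclusion $L^{h-1}\subset\cO_Y$.
\end{enumerate}
\end{Lemma}
\demo Let $\fa=(a_1,\ldots,a_n)$. Grade $P=A[t_1,\ldots,t_n,u]$ by $\deg t_i=1$ and $\deg u=-1$, and set $P_Y=P\otimes_A\cO_Y$. The extended Rees algebras
$$B=A[\fa T,T^{-1}],\qquad\cB=\cO_Y[LT,T^{-1}]$$
are graded quotients of $P$ and $P_Y$, by $t_i\mapsto a_iT$ and $u\mapsto T^{-1}$. We compute their duals.

\smallskip

{\sc Claim 1:} ${\bf R}\Hom_P(B,P)\simeq B(n-h)[-n]$.

\smallskip

The domain $B$ has a unique maximal homogeneous ideal, and $B/uB={\rm gr}_\fa(A)$. So $B$ is Gorenstein, and it has codimension $n$ in $P$. Hence ${\rm Ext}^i_P(B,P)$ vanishes for $i\neq n$, and for $i=n$ it is isomorphic to $B(b)$ for some integer $b$.

To find $b$, localize $A$ at a minimal prime of $\fa$ of codimension $h$. After an invertible linear change of the $t_i$, we may assume that $a_1,\ldots,a_h$ is a regular sequence and $a_{h+1}=\cdots=a_n=0$. Then $B$ is defined by the regular sequence
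$$ut_1-a_1,\ldots,ut_h-a_h,\;t_{h+1},\ldots,t_n.$$
The degrees add up to $n-h$, so $b=n-h$.

\smallskip

{\sc Claim 2:} ${\bf R}{\mathcal H}om_{P_Y}(\cB,P_Y)\simeq\cB(n-1)[-n]$.

\smallskip

Let $V$ be the kernel of $\cO_Y^n\to L$. It is a vector bundle of rank $n-1$ with $\det V\simeq L^{-1}$. Factor the presentation of $\cB$ as
$$P_Y\longrightarrow{\rm Sym}(L)[u]\longrightarrow\cB.$$
The first kernel is generated by $V$, placed in degree $1$. If $\varepsilon$ is a local generator of $L$ and $v$ is its copy in ${\rm Sym}_1(L)$, the second kernel is generated by $uv-\varepsilon$. Since $\varepsilon\mapsto uv-\varepsilon$ is linear, this kernel is generated by a copy of $L$ in degree $0$.

Thus $\cB$ is locally defined by a regular sequence of length $n$, and its conormal module is an extension of $L\otimes\cB$ by $V\otimes\cB(-1)$. The determinant of this module is $\cB(1-n)$. The only nonzero Ext sheaf is the $n$th, and it is the dual of this determinant. The claim follows.

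\smallskip

Now take a finite resolution $G$ of $B$ by finitely generated graded projective $P$-modules. Dualize the natural map $G\otimes_A\cO_Y\to\cB$ into $P_Y$. By the two claims we get, after a shift, a morphism
$$\kappa:\cB(h-1)\longrightarrow B\Lot_A\cO_Y$$
in the derived category of graded $P_Y$-modules. Let $\kappa_s$ be its component of degree $s$. Property (a) expresses linearity in the $t_i$.

Over $U=\Spec A\setminus V(\fa)$ the map $G\otimes_A\cO_Y\to\cB$ is a quasi-isomorphism. So $\kappa_0|_U$ is multiplication by a unit of $\Gamma(U,\cO_U)$, and this ring is $A$ because $h\geq 2$. Divide $\kappa$ by that unit. Then (b) holds on $U$, hence on the integral scheme $Y$. \qed

\medskip

Let $A\to R$ be a homomorphism to a Noetherian domain, with $\fa R\neq 0$. Let $Z$ be an integral, quasi-compact and separated scheme dominating $\Spec R$, such that $L:=\fa\cO_Z$ is invertible. Set
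\begin{equation}\label{omega}
\Omega_j:=\Hom_{{\bf D}(R)}\big(\RG(Z,L^{-j}),R\big)\qquad(j\geq 0).
\end{equation}
A section $b\in\Gamma(Z,L^i)$ defines a map $L^{-i-j}\to L^{-j}$, hence a map $\Omega_j\to\Omega_{i+j}$, written $\eta\mapsto bT^i\cdot\eta$. This makes $\bigoplus_j\Omega_j$ a graded module over $\bigoplus_i\Gamma(Z,L^i)T^i$. Note that $\eta\in\Omega_j$ can be evaluated at $1\in\Gamma(Z,L^{-j})$.

\begin{Proposition}\label{sigma}
There is a degree preserving homomorphism of $\cR(\fa)\otimes_AR$-modules
$$\sigma:\bigoplus_{s\geq 0}\Omega_{s+h-1}\longrightarrow\cR(\fa)\otimes_AR$$
such that $\sigma(\eta)=\eta(1)$ for $\eta\in\Omega_{h-1}$.
\end{Proposition}
\demo The universal property of the blowup gives a morphism $Z\to Y$, under which the line bundle $\fa\cO_Y$ pulls back to $L$. Since $\fa^s$ has a finite free resolution over $A$, the pullback of $\kappa_s$ is an element of
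$$\Hom\big(L^{s+h-1},\fa^s\Lot_A\cO_Z\big)=H^0\big(\fa^s\Lot_A\RG(Z,L^{-s-h+1})\big).$$
For $\eta\in\Omega_{s+h-1}$ define
$$\sigma(\eta):=(1\otimes\eta)(\kappa_s)\in H^0(\fa^s\Lot_AR)=\fa^s\otimes_AR.$$
This is $R$-linear in $\eta$. For $a\in\fa$, Lemma~\ref{kappa} (a) says that
$$(1\otimes a)(\kappa_{s+1})=(a\otimes 1)(\kappa_s)\quad\mbox{in}\quad H^0\big(\fa^{s+1}\Lot_A\RG(Z,L^{-s-h+1})\big).$$
Applying $1\otimes\eta$ gives $\sigma(aT\cdot\eta)=aT\cdot\sigma(\eta)$. The formula in degree $0$ follows from Lemma~\ref{kappa} (b). \qed

\begin{Corollary}\label{transfer}
Let $\fa\subset A$ be an ideal of linear type satisfying $(\ast)$. Let $A\to R$ be any homomorphism to a regular local ring, and suppose that $I:=\fa R\neq 0$. Then:
\begin{enumerate}
\item[{\rm (a)}] $\overline{I^{h-1}}\,\cS(I)$ is torsion-free.
\item[{\rm (b)}] $\overline{I^{s+h-1}}\subset I^s$ for every $s\geq 0$.
\end{enumerate}
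\end{Corollary}
\demo Let $Z$ be the normalized blowup of $I$. It is proper over $R$, since $R$ is analytically unramified, and $\overline{I^j}\subset\Gamma(Z,L^j)$. By Theorem~\ref{split} there is $\rho\in\Omega_0$ with $\rho(1)=1$. As $\cR(\fa)=\cS(\fa)$, there is a natural surjection $\cR(\fa)\otimes_AR\to\cS(I)$. Composing it with $b\mapsto\sigma(bT^{s+h-1}\cdot\rho)$ gives an $\cS(I)$-linear map
$$\gamma:\bigoplus_{s\geq 0}\overline{I^{s+h-1}}\,T^s\longrightarrow\cS(I)$$
which is the inclusion in degree $0$.

(a) Restrict $\gamma$ to $\overline{I^{h-1}}\,\cR(I)$ and apply Lemma~\ref{section} (a).

(b) The composite of $\gamma$ with $\cS(I)\to\cR(I)\subset R[T]$ is the inclusion on $I^{h-1}\cR(I)$. The source of $\gamma$ is torsion modulo this submodule, so the composite is the inclusion everywhere. Its image lies in $\cR(I)$. \qed

\subsection{The sharp exponent}

Any ideal with $n$ generators is a specialization of a complete intersection of codimension $n$, so Corollary~\ref{transfer} gives the exponent $n-1$. For integral closures one would now pass to a minimal reduction. This does not suffice here, since the symmetric algebra of $I$ is not determined by that of a reduction. The vanishing theorem supplies what is missing.

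\begin{Theorem}\label{sharp}
Let $(R,\fm)$ be a regular local ring and let $I\subset\fm$ be a nonzero ideal of analytic spread $\ell$. Then:
\begin{enumerate}
\item[{\rm (a)}] $\overline{I^{\ell-1}}\,\cS(I)$ is torsion-free.
\item[{\rm (b)}] $\cJ=\cL:g$ for every nonzero $g\in\overline{I^{\ell-1}}$. In particular, $\cJ=\cL:I^{\ell-1}$.
\end{enumerate}
Consequently, $\cJ=\cL:I^{d-1}$ for every nonzero ideal of a regular domain of dimension $d\geq 1$.
\end{Theorem}
\demo By Lemma~\ref{section} and localization it suffices to prove (a). After a faithfully flat extension we may assume that $R$ is complete with infinite residue field. Set $d=\dim R$. Choose generators $f_1,\ldots,f_n$ of $I$ such that $f_1,\ldots,f_\ell$ generate a reduction. If $\ell=1$ then $I=(f_1)$, because $R$ is normal, and there is nothing to prove. Assume that $\ell\geq 2$.

Let $X$ be the blowup of $I$. In residue characteristic $0$, let $Z\to X$ be a projective resolution of singularities, which exists by Hironaka's theorem. Otherwise let $Z=X^+$. The line bundle $L=I\cO_Z$ is generated by $f_1,\ldots,f_\ell$, and $\overline{I^j}\subset\Gamma(Z,L^j)$ since $Z$ is normal. Define $\Omega_j$ by (\ref{omega}).

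Let $E=H^d_\fm(R)$, the injective hull of $R/\fm$. Since $R={\bf R}\Hom(E,E)$, every complex $N$ of $R$-modules satisfies
$$\Hom_{{\bf D}(R)}(N,R)=\Hom_{{\bf D}(R)}(N\Lot_RE,E)=\Hom_R(H^d_\fm(N),E).$$
Thus $\Omega_j$ is the Matlis dual of $H_j:=H^d_\fm(\RG(Z,L^{-j}))$.

\smallskip

{\sc Claim 1:} There is $\rho\in\Omega_0$ with $\rho(1)=1$.

\smallskip

Dually, we need $H^d_\fm(R)\to H_0$ to be injective. If $Z$ is a resolution, this follows from Theorem~\ref{split}. If $Z=X^+$, the map is the filtered colimit of the corresponding maps for the finite covers of $X$, and each of these is injective by the same theorem.

\smallskip

{\sc Claim 2:} $\Omega_j=\sum_{i=1}^\ell f_iT\cdot\Omega_{j-1}$ for every $j\geq\ell$.

\smallskip

The Koszul complex of $f_1,\ldots,f_\ell$ gives an exact sequence on $Z$
$$0\to L^{-j}\to(L^{1-j})^{\oplus\ell}\to(L^{2-j})^{\oplus\binom{\ell}{2}}\to\cdots\to L^{\ell-j}\to 0.$$
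No exponent of $L$ here is positive. By Theorem~\ref{vanish}, the functors $H^i_\fm(\RG(Z,-))$ with $i<d$ vanish on all the terms. Working from right to left, they vanish on the cokernel of the first map as well. Hence $H_j\to H_{j-1}^{\oplus\ell}$ is injective, and the claim is the dual statement.

\smallskip

Apply Proposition~\ref{sigma} to the ideal $\fa=(X_1,\ldots,X_\ell)$ of the local ring $A=R[X_1,\ldots,X_\ell]_{(\fm,X_1,\ldots,X_\ell)}$, with $X_i\mapsto f_i$. Composing with the natural map $\cR(\fa)\otimes_AR=\cS(\fa)\otimes_AR\to\cS(I)$, we get a degree preserving map
$$\sigma:\bigoplus_{s\geq 0}\Omega_{s+\ell-1}\longrightarrow\cS(I).$$
Both sides are modules over $R[t_1,\ldots,t_n]$, with $t_i$ acting on the left as $f_iT$. So far $\sigma$ is only known to be linear over $R[t_1,\ldots,t_\ell]$.

\smallskip

{\sc Claim 3:} $\sigma$ is linear over $R[t_1,\ldots,t_n]$.

\smallskip

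For $i>\ell$ set $\delta(\eta)=\sigma(f_iT\cdot\eta)-t_i\sigma(\eta)$. The map $\delta$ is linear over $R[t_1,\ldots,t_\ell]$. By Claim 2 it is enough to show that it vanishes on $\Omega_{\ell-1}$. As $f_1t_i=f_it_1$ in $\cS(I)$,
$$f_1\delta(\eta)=f_i\big(\sigma(f_1T\cdot\eta)-t_1\sigma(\eta)\big)=0.$$
For $\eta\in\Omega_{\ell-1}$ the element $\delta(\eta)$ lies in $\cS(I)_1=I$, which is torsion-free. So $\delta(\eta)=0$, as claimed.

\smallskip

It follows that $bT^s\mapsto\sigma(bT^{s+\ell-1}\cdot\rho)$ is an $\cS(I)$-linear map
$$\bigoplus_{s\geq 0}\overline{I^{s+\ell-1}}\,T^s\longrightarrow\cS(I).$$
In degree $0$ it sends $b$ to $b\rho(1)=b$. Lemma~\ref{section} (a) completes the proof. \qed

\begin{Example}\label{optimal}\rm
The exponent is optimal for every $\ell\geq 2$. In $k[x_1,\ldots,x_\ell]$, localized at the origin, set $f_0=x_1\cdots x_\ell$ and $f_i=x_i^\ell$ for $1\leq i\leq\ell$. The ideal $I=(f_0,\ldots,f_\ell)$ has analytic spread $\ell$, and $F=t_0^\ell-t_1\cdots t_\ell\in\cJ$. The binomial generators of $\cL$ which involve $t_0$ are $x_i^{\ell-1}t_0-(f_0/x_i)t_i$. Therefore
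$$\cL\subset(x_1^{\ell-1},\ldots,x_\ell^{\ell-1},t_1,\ldots,t_\ell),$$
and $f_0^{\ell-2}F\notin\cL$.
\end{Example}

\subsection{Iterated syzygies and the special fiber}

The passage from $I$ to $\cL$ can be iterated. Set $\cL^{(0)}=0$ and
$$\cL^{(j+1)}:=\Big\{\sum t_iF_i\;\Big|\;F_i\in R[\bt],\ \sum f_iF_i\in\cL^{(j)}\Big\}.$$
These are homogeneous ideals contained in $\cJ$, and $\cL^{(1)}=\cL$. Each step amounts to computing the syzygies of $\ff$ over $R[\bt]/\cL^{(j)}$.

\begin{Corollary}\label{iterate}
Let $R$ be a Noetherian domain and $I\neq 0$. If $I^e\cS(I)$ is torsion-free, then $\cJ=\cL^{(e+1)}$. In particular, $\cJ=\cL^{(\ell)}$ in the situation of {\rm Theorem~\ref{sharp}}, whatever the relation type of $I$.
\end{Corollary}
\demo Write a form $F\in\cJ\cap I^rR[\bt]$ as $\sum t_iF_i$, with forms $F_i\in I^rR[\bt]$. Then $F'=\sum f_iF_i$ is a form in $\cJ\cap I^{r+1}R[\bt]$, and $F'\in\cL^{(j)}$ implies $F\in\cL^{(j+1)}$. Starting from any form in $\cJ$, after $e$ such steps we reach $\cJ\cap I^eR[\bt]$, which lies in $\cL^{(1)}$ by Lemma~\ref{section} (b). \qed

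\medskip

Bus\'e and Jouanolou (\cite{BJ}) recover the image of a rational map from a graded piece of $\cS(I)$ when $I$ is of linear type off the irrelevant ideal. The following needs no hypothesis on the base locus.

\begin{Corollary}\label{image}
Let $I\subset k[\xx]$ be generated by nonzero forms $f_1,\ldots,f_n$ of degree $\delta\geq 1$, and let $W\subset{\mathbb P}^{n-1}$ be the closed image of the rational map they define. Set $r=\dim W$. The homogeneous ideal of $W$ is $(\cL:f_1^{\,r})\cap k[\bt]$. In particular, it is determined by $f_1$ and the syzygies of $\ff$ whose entries have degree at most $r\delta$.
\end{Corollary}
\demo The ideal of $W$ is $\cJ\cap k[\bt]$, and $\ell(I_{(\xx)})=r+1$. Theorem~\ref{sharp} gives $\cJ=\cL:f_1^{\,r}$ after localizing at $(\xx)$, hence also before, by homogeneity. The last assertion follows by comparing degrees in $\xx$. \qed

\section{Three classes of perfect ideals}

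We now ask when the exponent can be bounded by the codimension alone.

\subsection{Licci ideals}

Two proper ideals $I,I'$ of a regular local ring are {\em linked} if $I'=(\alpha):I$ and $I=(\alpha):I'$ for a regular sequence $\alpha$. If $I$ is perfect of codimension $h$ and $(\alpha)\subsetneq I$ is a complete intersection of codimension $h$, then $I'=(\alpha):I$ is perfect and linked to $I$, and $I'/(\alpha)$ is a canonical module of $R/I$ (\cite{PS}). An ideal is {\em licci} if a finite chain of links joins it to a complete intersection. Perfect ideals of codimension $2$ and Gorenstein ideals of codimension $3$ are licci (\cite{PS}, \cite{Wat}).

The next lemma uses the generic links of Huneke and Ulrich (\cite{HU}). We include a proof because we need an actual specialization map. Let $r(-)$ denote Cohen--Macaulay type.

\begin{Lemma}\label{deform}
Let $I$ be a licci ideal of codimension $h$ in a regular local ring $(R,\fm)$. There are a finite set ${\bf y}$ of variables and a licci ideal $\fa$ of codimension $h$ in $A=R[{\bf y}]_{(\fm,{\bf y})}$ whose image in $A/({\bf y})=R$ is $I$, and such that
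\begin{equation}\label{G}
\mu(\fa_p)\leq\hht p\quad\mbox{and}\quad r(A_p/\fa_p)\leq\max\{1,\hht p-h\}
\end{equation}
for every prime $p\supset\fa$.
\end{Lemma}
\demo For a complete intersection take $A=R$. Assume that $(A,\fa)$ has been found for $I$, and let $I'=(\alpha_1,\ldots,\alpha_h):I$ be a link. Let $a_1,\ldots,a_n$ generate $\fa$, with images $f_1,\ldots,f_n$ in $R$, and write $\alpha_i=\sum_jc_{ij}f_j$ with $c_{ij}\in R$.

Take new variables $Z=(z_{ij})$ and put $\beta_i=\sum_jz_{ij}a_j$. Let ${\bf y}'$ consist of ${\bf y}$ and the $z_{ij}-c_{ij}$. Set
$$A'=R[{\bf y}']_{(\fm,{\bf y}')},\qquad\fa'=(\beta):\fa A'.$$
The sequence $\beta$ lifts $\alpha$, so it is regular. The sequence ${\bf y}'$ is regular on the Cohen--Macaulay rings $A'/\fa A'$ and $A'/(\beta)$, by a dimension count. Hence the formation of
$$\fa'/(\beta)=\Hom(A'/\fa A',A'/(\beta))$$
commutes with reduction modulo ${\bf y}'$ (\cite[Proposition 3.3.3]{BH}). So $\fa'$ has image $I'$ in $R$. In particular it is a proper ideal linked to $\fa A'$, and it is licci.

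To check (\ref{G}), take a prime $q\supset\fa'$, regard it as a prime of $A[Z]$, and set $p=q\cap A$. If $\fa\not\subset p$, then $\fa'_q=(\beta)_q$ and we are done.

Suppose that $\fa\subset p$ and set $\mu=\mu(\fa_p)$. After an invertible linear change of the variables $Z$ over $A_p$, we may assume that $a_j=0$ for $j>\mu$. Let $v$ be the rank over the residue field of $q$ of the first $\mu$ columns of $Z$. The canonical module of $A'_q/\fa'_q$ is $\fa A'_q/(\beta)$, so this ring has type $r'=\mu-v\geq 1$. In the space of $h\times\mu$ matrices, those of rank at most $v$ have codimension $(h-v)(\mu-v)$. Therefore
$$\hht q\geq\hht p+(h-v)(\mu-v)\geq\mu+h-v=h+r'.$$
This is the second inequality in (\ref{G}), and it shows that $\hht q\geq h+1$. Finally, $\fa'_q/(\beta)$ is a canonical module of $A'_q/\fa A'_q$, so
$$\mu(\fa'_q)\leq h+r(A_p/\fa_p)\leq\max\{h+1,\hht p\}\leq\hht q.$$
This is the first inequality. \qed

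\begin{Theorem}\label{licci}
Let $I$ be a licci ideal of codimension $h\geq 2$ in a regular local ring. Then:
\begin{enumerate}
\item[{\rm (a)}] $\overline{I^{h-1}}\,\cS(I)$ is torsion-free.
\item[{\rm (b)}] $\cJ=\cL^{(h)}=\cL:g$ for every nonzero $g\in\overline{I^{h-1}}$.
\item[{\rm (c)}] $\overline{I^{s+h-1}}\subset I^s$ for every $s\geq 0$.
\end{enumerate}
\end{Theorem}
\demo Let $\fa\subset A$ be as in Lemma~\ref{deform}. Being licci, $\fa$ has Cohen--Macaulay Koszul homology modules (\cite{HuLink}). In a Gorenstein local ring, an ideal with this property and with $\mu(\fa_p)\leq\hht p$ for all $p\supset\fa$ is of linear type and has a Gorenstein associated graded ring (\cite{HSV}). The same inequality shows that $\fa$ is generically a complete intersection. So Corollary~\ref{transfer} gives (a) and (c). Part (b) follows from Lemma~\ref{section} and Corollary~\ref{iterate}. \qed

\medskip

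The ideal of Example~\ref{optimal} has codimension $\ell$ and is linked to the complete intersection $(x_1^{\ell-1},\ldots,x_\ell^{\ell-1})$. Thus the exponent in (a) and (b) is optimal in every codimension.

\subsection{Perfect ideals of codimension $2$}

For the ideals which motivated this work the outcome is as follows.

\begin{Corollary}\label{codim2}
Let $I$ be a perfect ideal of codimension $2$ in a regular domain $R$, and let $f\in I$ be nonzero. Then:
\begin{enumerate}
\item[{\rm (a)}] $\cJ=\cL:f=\cL:I$. Hence $\cR(I)\simeq f\cS(I)$ as $\cS(I)$-modules.
\item[{\rm (b)}] $\cJ$ consists of the polynomials $\sum t_iF_i$ such that $(F_1,\ldots,F_n)$ is a syzygy of $\ff$ over $\cS(I)$.
\item[{\rm (c)}] $\cA$ is isomorphic to the kernel of $\cS_{R/I}(I/I^2)\to{\rm gr}_I(R)$.
\item[{\rm (d)}] $\overline{I^{s+1}}\subset I^s$ for every $s\geq 0$.
\end{enumerate}
\end{Corollary}
\demo By Theorem~\ref{licci} and localization, (d) holds and $\cA\cap I\cS(I)=0$. Then (a) and (b) follow from Lemma~\ref{section} and Corollary~\ref{iterate}. The kernel in (c) is $\cA/(\cA\cap I\cS(I))$. \qed

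\begin{Remark}\rm
(i) Suppose that $R=k[\xx]$ and that the $n\times(n-1)$ Hilbert--Burch matrix $\varphi$ is linear. Its Jacobian dual matrix $B$ is defined by $\bt\cdot\varphi=\xx\cdot B$, and $\cS(I)$ is also the symmetric algebra of ${\rm coker}\,B$ over $k[\bt]$. By (a), the special fiber of $I$ is isomorphic to the cyclic submodule of ${\rm Sym}_{n-1}({\rm coker}\,B)$ generated by any one maximal minor of $\varphi$. This holds in any number of variables and, in three variables, for every value of the chaos invariant of \cite{DRS}.

(ii) The maximal minors of $\varphi$ are Jacobian minors of $\bt\cdot\varphi$ with respect to $\bt$. In this sense (a) is akin to the Jacobian theorems of \cite{LS} and \cite{Hic}. Note that $\cL$ need not be a complete intersection.
\end{Remark}

\subsection{Monomial perfect ideals of codimension $3$}

Theorem~\ref{licci} might suggest a bound in terms of projective dimension. There is none.

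\begin{Theorem}\label{codim3}
Let $k$ be a field and let $e\geq 0$. There is a squarefree monomial ideal $I$ in a polynomial ring over $k$, perfect of codimension $3$, such that:
\begin{enumerate}
\item[{\rm (a)}] $I^e\cJ\not\subset\cL$.
\item[{\rm (b)}] $\overline{I^{s+e}}\not\subset I^s$ for some $s\geq 1$.
\end{enumerate}
\end{Theorem}

By homogeneity, both failures persist in the local ring at the origin. The ideal comes from a system of lines which is hard to pierce, in the spirit of Alon's lower bound for $\varepsilon$-nets (\cite{Alon}). We only need abstract lines, and the standard deletion method provides them.

\begin{Lemma}\label{lines}
Fix $m\geq 1$, and let $M,M'$ be disjoint sets of even size $N$. If $N$ is large enough, there is a family $\cE$ of subsets of $M\cup M'$, called lines, such that:
\begin{enumerate}
\item[{\rm (i)}] every line has $m$ points in $M$ and $m$ points in $M'$;
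\item[{\rm (ii)}] two distinct lines share at most one point;
\item[{\rm (iii)}] if $U\subset M$ and $U'\subset M'$ have $N/2$ points each, then $U\cup U'$ contains more than $2N$ lines.
\end{enumerate}
\end{Lemma}
\demo Choose $24\cdot 9^mN$ sets satisfying (i), uniformly and independently. For $N\geq 6m$, each of them lies in a given $U\cup U'$ with probability at least $9^{-m}$. By the Chernoff bound, the probability that at most $12N$ of them do so is at most $\exp(-3N)$. There are at most $4^N$ pairs $(U,U')$. So, with probability tending to $1$, every $U\cup U'$ contains more than $12N$ of the chosen sets, counted with repetition.

Two of the chosen sets share at least two points with probability at most $\binom{2m}{2}(m/N)^2$. The expected number of such pairs is therefore bounded independently of $N$. With probability tending to $1$ there are at most $N$ of them. Delete one member of each. \qed

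\medskip

\noindent{\bf Proof of Theorem~\ref{codim3}.} Apply Lemma~\ref{lines} with $m=2(e+1)$ and $N\geq 6m$. For each pair of disjoint lines, add a new point lying on these two lines only. Now any two lines meet in exactly one point. In $k[x_\lambda\,|\,\lambda\in\cE]$ let $I$ be generated by the monomials
$$f_p=\prod_{\lambda\not\ni p}x_\lambda,$$
where $p$ runs over all points, old and new.

The sets $\{\lambda\,|\,p\in\lambda\}$ with at least two elements are the rank two flats of a simple matroid on $\cE$. It has rank $3$, since by (iii) no point lies on all lines. The corresponding $f_p$ are the monomials of its cocircuits, and every other $f_p$ is a multiple of one of these. So $I$ is the Stanley--Reisner ideal of the independence complex of the dual matroid. Matroid complexes are Cohen--Macaulay (\cite[Chapter III]{Sta}), hence $I$ is perfect of codimension $3$.

For a multiset $S$ of points, let $S(\lambda)$ count its members on $\lambda$, and write $f^S=\prod_{p\in S}f_p$ and $t^S=\prod_{p\in S}t_p$. The exponent of $x_\lambda$ in $f^S$ is $|S|-S(\lambda)$.

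\smallskip

{\sc Claim:} If $|S|\leq N$ and $S$ misses at least $N/2$ points of each of $M$ and $M'$, then $S(\lambda)=0$ for some line $\lambda$.

\smallskip

Indeed, by (iii) more than $2N$ lines contain no old point of $S$, while the new points of $S$ lie on at most $2N$ lines.

\smallskip

(a) By (i), $f^M=f^{M'}=\prod_\lambda x_\lambda^{N-m}$. Thus $F=t^M-t^{M'}\in\cJ$. Let $g=f_p^e$ for some point $p$, and suppose that $gF\in\cL$.

The ideal $\cL$ is generated by the binomials $wt_a-w't_b$, where $w,w'$ are monomials with $wf_a=w'f_b$. So $gt^M$ and $gt^{M'}$ are joined by a chain of monomials $w_it^{S_i}$ in which $w_if^{S_i}=gf^M$ for all $i$, and consecutive multisets differ by the replacement of one point. Comparing exponents of $x_\lambda$ gives
$$S_i(\lambda)\geq m-e>0\quad\mbox{for all $i$ and $\lambda$.}$$
The number of points of $M$ missed by $S_i$ goes from $0$ to $N$ in steps of at most one, so it equals $N/2$ for some $i$. This $S_i$ has at most $N/2$ members in $M'$, and the claim is contradicted.

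(b) Set $w=\prod_\lambda x_\lambda^{(N-m)/2}$ and $s=N/2-e$. Since $w^2=f^M\in I^N$, one has $w\in\overline{I^{s+e}}$. If $w\in I^s$, then $f^S$ divides $w$ for some $S$ of size $s$. This forces $S(\lambda)\geq m/2-e=1$ for every $\lambda$. As $s\leq N/2$, the claim is again contradicted. \qed

\end{document}
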